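\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\sQ}{\mathsf{Q}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\begin{document}

\title[Non-radial scattering below the ground state]{Scattering below the Ground State for the Subsonic Zakharov System on $\R^3$ without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
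We consider large non-radial solutions of the three-dimensional Zakharov system. The main result is that a solution in the potential well of the ground state scatters whenever the ion sound speed exceeds an absolute multiple of its energy and its wave datum lies in $\dot H^{-\sigma}$ for some $\sigma>0$. The ground state threshold is sharp. No symmetry, angular regularity or spatial weight is assumed, and the $\dot H^{-\sigma}$ norm may be arbitrarily large. The nonlinear part of the wave gains almost one derivative, uniformly in time. The proof combines a global-in-time trilinear estimate, a criterion which turns decay in the time average into scattering, and a rigidity theorem for invariant measures of the flow.
\end{abstract}

\maketitle

\section{Introduction}

We study the long-time behavior of large solutions of the Zakharov system
\begin{equation}\label{eq:Z}
\begin{cases}
iu_t+\Delta u=nu,\qquad x\in\R^3,\ t\in\R,\\
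\alpha^{-2}n_{tt}-\Delta n=\Delta|u|^2 .
\end{cases}
\end{equation}
This system describes Langmuir waves in a plasma \cite{Za}. The complex function $u$ is the amplitude of the electric field, the real function $n$ is the fluctuation of the ion density, and $\alpha>0$ is the ion sound speed. Put $D=(-\Delta)^{1/2}$ and $N=n+i(\alpha D)^{-1}n_t$. The mass and the energy
\[
M=\|u\|_2^2,\qquad E=\|\nabla u\|_2^2+\tfrac12\|N\|_2^2+\int n|u|^2\,dx
\]
are conserved, so the energy space for $(u,N)$ is $H^1\times L^2$. If $Q$ is the positive radial solution of $-\Delta Q+Q=Q^3$, then $(e^{it}Q,-Q^2)$ solves \eqref{eq:Z} for every $\alpha$. Its mass and its energy both equal $\|Q\|_2^2$.

Local well-posedness in the energy space is due to Bourgain and Colliander \cite{BC}. Rougher data are treated in \cite{GTV,BH}. Compaan \cite{Co} showed that the nonlinear part of the flow is smoother than the data on the interval of existence, and used the analogous fact to study the long-time dynamics of the Klein-Gordon-Schr\"odinger system.

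Scattering is difficult in three dimensions, because the nonlinearity is quadratic and resonant and sound waves decay only like $1/t$. Guo and Nakanishi \cite{GN1} proved it for small radial data. Guo, Nakanishi and Wang \cite{GNW} extended this to all radial data in the potential well of $Q$. Without symmetry, scattering was obtained for small data with spatial weights \cite{HPS} or with an angular derivative \cite{GLNW,Guo}. The non-radial problem is listed as open in \cite{GN2}, and Candy and Nakanishi \cite{CN} point out that it is open in every translation-invariant space, even for small data. The recent scattering theorem \cite{BoCh} for the Klein-Gordon-Schr\"odinger system also assumes radial symmetry. On the other hand, non-radial scattering in the whole well is known for the cubic Schr\"odinger equation \cite{DHR}, which is the limit $\alpha=\infty$ of \eqref{eq:Z}, and for the Zakharov system in four dimensions \cite{Ca,CN}.

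Here we prove the non-radial version of the theorem of \cite{GNW} in the subsonic regime $\alpha\geq\alpha_0E$, where $\alpha_0$ is an absolute constant. The only further assumption is that $N(0)\in\dot H^{-\sigma}$ for some $\sigma>0$. This is translation invariant, involves no smallness, and holds for instance when $N(0)\in L^2\cap L^q$ with $1\le q<2$. We do not remove this assumption, and we do not treat small sound speeds.

The main obstacle is the resonance in which two Schr\"odinger waves and a sound wave travel along the same line. It is scale invariant. A beam of angular width $\theta$, length $\theta^{-2}$ and radius $\theta^{-1}$ interacts with the same strength for every small $\theta$, although its amplitude tends to zero. Thus decay of $\|u(t)\|_4$ does not make the interaction small. We first prove a trilinear estimate which locates the interaction on such beams. We then show that every thin beam emits a free wave, and that Bessel's inequality limits the number of emissions. The trilinear estimate loses a small power at low sound frequencies, and no conservation law controls the corresponding norm. We show that the times at which this loss matters are exponentially rare. This reduces scattering to decay in the time average, which follows from a virial identity for subsonic motion and from Cherenkov radiation for supersonic motion.

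Several tools are borrowed. The function spaces are those of \cite{HHK}. Subdividing time and extracting a bubble from each interval goes back to \cite{Bo}. Trilinear transversality for \eqref{eq:Z} was exploited locally in time in \cite{BH}, and a transference theory for trilinear restriction estimates, with an application to a quadratic Schr\"odinger equation on $\R^3$, is developed in \cite{BBC}. We also use the directional bilinear estimates of \cite{PV}, the level set decomposition of \cite{KT}, and a virial identity of the type found in \cite{Me,GNW}. Our invariant measures modulo translations are in the spirit of \cite{MV}.

Section \ref{notation} fixes notation and Section \ref{statements} states the results. The scattering criterion is proved in Section \ref{criterionProof} and the main theorem in Section \ref{wellProof}. The trilinear estimates are proved last, in Section \ref{estimateProof}.

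\section{Notation \& Function Spaces}\label{notation}

We write $\lb f,g\rb=\int f\bar g\,dx$ and $\lb k\rb=(1+k^2)^{1/2}$. The letters $C$ and $c,\delta$ denote large and small positive constants which may change from line to line. Replacing $(u,N)$ by $(\alpha^{-1}u,\alpha^{-2}N)(\alpha^{-2}t,\alpha^{-1}x)$ changes $(\alpha,E,M)$ into $(1,E/\alpha,\alpha M)$. So, except in the statement of Theorem \ref{main}, we work with
\begin{equation}\label{eq:tZ}
iu_t+\Delta u=nu,\qquad iN_t-DN=D|u|^2,\qquad n=\re N .
\end{equation}
We use the following local theory. The system is locally well-posed in $H^1\times L^2$, with persistence of regularity and a lifespan depending on the norm \cite{BC,GTV}. For $\frac12<s<1$ there is $b>\frac12$ such that $e^{-it\Delta}u\in H^b_tH^s_x$ on compact time intervals \cite{GTV}. Solutions which are weakly continuous in $H^1\times L^2$ are unique \cite{MN}.

The \emph{profiles} of $u$ and $N$ are $e^{-it\Delta}u(t)$ and $e^{itD}N(t)$. A \emph{free wave} has constant profile. For a Hilbert space $H$, we let $\var_p(f;I,H)$ be the $p$-variation of the profile of $f$ on $I$. A \emph{step solution} is a finite sum $f=\sum1_If_I$, where the $I$ are disjoint bounded intervals and the $f_I$ are free waves. We put $[f]^2=\sum\|f_I\|_H^2$. By default $H=L^2$.

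\begin{lem}\label{steps}
Let $1<p<2$ and let $I$ be compact.
\begin{enumerate}[(a)]
\item If $f$ is continuous and $\sup_I\|f\|_H+\var_p(f;I,H)\le1$, then $f=\sum f_l$ on $I$, where the $f_l$ are step solutions and $\sum[f_l]\lesssim1$.
\item If $|\int\lb F,w\rb dt|\le[w]^{1-\delta}\sup_t\|w\|^\delta$ for all step solutions $w$ on $I$ with values in the dual of $H$, and $p'(1-\delta)<2$, then the Duhamel integral of $F$ has $p$-variation $O(1)$ in $H$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) is the embedding $V^p\subset U^2$ of \cite[Section 2]{HHK}. In (b) it suffices to test against $w$ with $\sum\|w_J\|^{p'}\le1$. There are $O(2^{lp'})$ steps of size about $2^{-l}$, and they contribute $O(2^{l(p'(1-\delta)/2-1)})$.
\end{proof}

For the sound wave we use homogeneous dyadic projections $N_\mu=P_\mu N$. For the Schr\"odinger part we use inhomogeneous ones, $u_\lambda$ with $\lambda\geq1$. Both nonlinearities are dual to the form
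\[
\Lambda(N,u_1,u_2)=\iint N\,\bar u_1\,u_2\,dx\,dt .
\]
We call its arguments $f_0,f_1,f_2$, and now describe its decomposition.

Let the frequencies $\xi,\eta_1,\eta_2$ of the arguments have dyadic sizes $\mu,\lambda_1,\lambda_2$. Put
\[
\lambda=\max\{\lambda_1,\lambda_2\},\qquad\lambda_{\min}=\min\{\lambda_1,\lambda_2\},\qquad L=1+\lambda+\mu^{-1}.
\]
Since $\eta_1=\xi+\eta_2$, we have $\mu\lesssim\lambda$. With $\omega=\xi/|\xi|$, the resonance function is
\begin{equation}\label{eq:res}
\Omega=|\eta_1|^2-|\eta_2|^2-|\xi|=|\xi|\varsigma,\qquad
\varsigma=2\eta_1\cdot\omega-|\xi|-1=2\eta_2\cdot\omega+|\xi|-1 .
\end{equation}
A smooth cutoff splits $\Lambda$ into a \emph{far part}, where $|\varsigma|\geq c\lambda$, and a \emph{near part}, where $|\varsigma|\le2c\lambda$. In the near part $|\eta_1|\approx\lambda_{\min}\approx\lambda$, because $2\eta_1\cdot\omega\geq1+\varsigma$ and $\big||\eta_1|-|\eta_2|\big|\le1+|\varsigma|$. We split it smoothly according to dyadic $\theta\lesssim1$ and $A\geq1$ with
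\[
|\eta_1\times\omega|\approx\lambda\theta,\qquad 1+\frac{|\varsigma|}{\lambda\theta^2}\approx A,\qquad\text{and set}\qquad r=\mu\theta,\quad\ell=\min\{A\lambda\theta^2,\mu\}.
\]
Next we localize $\omega$ to caps of radius $c_0\theta$, where $c_0$ is a small absolute constant. For each cap we cover $\R^3$ by a lattice of boxes of size $c_0\ell\times c_0r\times c_0r$, whose first side, the \emph{axis}, is parallel to the center of the cap. Let $P_B$ be a subordinate smooth partition of unity of product type. The near part becomes a sum of forms $\Lambda_b$, indexed by the \emph{triples} of boxes $b=(B_0,B_1,B_2)$ on which it does not vanish. These have three properties.

\smallskip
\noindent(D1) Within a triple, $\omega$, $|\eta_1\times\omega|$ and $\varsigma$ vary by $O(c_0\theta)$, $O(c_0\lambda\theta)$ and $O(c_0A\lambda\theta^2)$, and the cutoffs are smooth at the scale of the boxes. By Fourier series, $\Lambda_b$ is an absolutely convergent combination of values of $\Lambda$ on spatial translates of the $P_{B_k}f_k$.

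\smallskip
\noindent(D2) Fix $\theta$ and $A$. Given $\eta_1$, there are $O(1)$ possible caps, and \eqref{eq:res} determines $|\xi|$ up to $O(\ell)$. So each point lies in $B_1$ for $O(1)$ triples. If $\mu\ll\lambda$, the same holds for $B_2$. If $\mu\approx\lambda$, it holds for $B_0$, since $\xi$ then determines $\eta_1$ up to $O(1)$ boxes. The remaining position, $o=0$ or $o=2$ respectively, is called \emph{exceptional}. In any position, a box occurs in at most $L^C$ triples.

\smallskip
\noindent(D3) Two boxes whose axes make an angle $\vartheta$ meet in measure $O(\ell\ell'r/\vartheta)$. Hence, if $A,A'\le1/\eta$ and $|B\cap B'|\geq\eta(|B||B'|)^{1/2}$, then $\theta/\theta'$, $\theta'/\theta$ and $\vartheta/\theta$ are at most $(L/\eta)^C$.

\smallskip
We count the far part as one more triple, with $\theta=A=1$, with $B_k$ a ball of radius $C\lambda$, and with $P_{B_k}=1$. The concentration of $f_k$ on a triple is
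\[
\fc_b(f_k)=A^{-1}|B_k|^{-1/2}\|P_{B_k}f_k\|_{L^\infty_{t,x}}\lesssim\sup_t\|f_k(t)\|_2 .
\]

\section{Statement of Results}\label{statements}

A solution \emph{scatters} if its profile converges in $H^1\times L^2$. We write $(u_0,N_0)$ for its initial data.

\begin{thm}\label{main}
There is an absolute constant $\alpha_0$ with the following property. Let $(u_0,N_0)\in H^1\times L^2$ satisfy
\begin{equation}\label{eq:well}
EM<\|Q\|_2^4,\qquad\|u_0\|_2\|\nabla u_0\|_2<\|Q\|_2\|\nabla Q\|_2,
\end{equation}
and let $N_0\in\dot H^{-\sigma}$ for some $\sigma>0$. If $\alpha\geq\alpha_0E$, then the solution of \eqref{eq:Z} is global and scatters as $t\to\pm\infty$. Moreover,
\[
\sup_{t\in\R}\|N(t)-e^{-i\alpha tD}N_0\|_{H^\beta}<\infty\qquad\text{for every }\beta<1 .
\]
\end{thm}

The standing waves obtained by rescaling $Q$ show that \eqref{eq:well} is sharp for every $\alpha$. For $\alpha\geq2\alpha_0\|Q\|_2^2$, the theorem applies throughout the well in which the action $E+M$ is less than that of $Q$. The last assertion makes the wave smoothing of \cite{Co} uniform in time.

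Theorem \ref{main} rests on the following criterion, which allows mass and energy far above the threshold \eqref{eq:well} when the energy is small.

\begin{thm}\label{criterion}
There is an absolute constant $\epsilon_0>0$ with the following property. Let $(u,N)$ solve \eqref{eq:tZ} on $[0,\infty)$, with $N_0\in\dot H^{-\sigma}$ for some $\sigma>0$, and suppose that
\begin{equation}\label{eq:small}
\cE:=\sup_t\big(\|\nabla u\|_2^2+\|N\|_2^2\big)\le\epsilon_0(1+M)^{-3/4}.
\end{equation}
Then the solution scatters as $t\to\infty$ if and only if
\begin{equation}\label{eq:mean}
\liminf_{T\to\infty}\frac1T\int_0^T\|u(t)\|_4^4\,dt=0 .
\end{equation}
In that case $N(t)-e^{-itD}N_0$ is bounded in $H^\beta$ for every $\beta<1$.
\end{thm}

The analytic input consists of two propositions. The first is a global-in-time counterpart of the bilinear estimates in \cite{Co}.

\begin{prop}\label{trilinear}
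For every $\epsilon>0$ there is $\delta>0$ such that the following holds. Let $f_0,f_1,f_2$ be step solutions at frequencies $\mu,\lambda_1,\lambda_2$, with $[f_k]\le1$. Then for every set $\cF$ of triples and each $k\in\{0,1,2\}$,
\[
\sum_{b\in\cF}|\Lambda_b(f_0,f_1,f_2)|\lesssim L^\epsilon\,\lambda^{-1}\lambda_{\min}^{1/2}\,\sup_{b\in\cF}\fc_b(f_k)^\delta .
\]
If $\lambda_{\min}\ll\lambda$, then also $|\Lambda(f_0,f_1,f_2)|\lesssim\lambda^{-1}\lambda_{\min}^{1/2}$.
\end{prop}

For a free sound wave $N$ and $\mu\le1$, let $\cS_\mu(N;I)$ be the supremum of $|\Lambda(N_\mu,u_1,u_2)|$ over step solutions $u_1,u_2$ supported in $I$ with $[u_j]\le1$. Proposition \ref{trilinear} gives
\begin{equation}\label{eq:Striv}
\cS_\mu(N;\R)\lesssim\mu^{-\epsilon}\|N_\mu\|_2 .
\end{equation}
The second proposition says that this is rarely close to sharp. Put $W_\mu=\exp(\mu^{-1/10})$.

\begin{prop}\label{low}
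There are absolute constants $C_1$ and $\gamma_0>0$ such that the following holds for free sound waves with $\|N\|_2\lesssim1$.
\begin{enumerate}[(a)]
\item If $0<\gamma<\gamma_0$, then any family of disjoint intervals has $O_\gamma(\mu^{-C_1\gamma})$ members with $\cS_\mu(N;I)\geq\frac12\mu^\gamma$.
\item If $N=\int_Je^{-i(t-t')D}DG(t')\,dt'$ for a fixed interval $J$ with $|J|\le W_\mu$, and $\|G\|_{L^\infty_tL^1_x}\lesssim1$, then $\cS_\mu(N;\R)\lesssim\mu^{\gamma_0}$.
\end{enumerate}
\end{prop}

\section{Proof of Theorem \ref{criterion}}\label{criterionProof}

Scattering implies $\|u(t)\|_4\to0$, so only the converse needs proof. Constants in this section may depend on the solution, except in Lemma \ref{chain}. Fix $s\in(\frac12,1)$ and $0<\gamma<\min\{\sigma,\gamma_0,\frac1{100},\frac1{100C_1}\}$, and put $\epsilon=\frac14\min\{\gamma,1-s,s-\frac12\}$. Choose $p_0<p<2$ so close to $2$ that Lemma \ref{steps}(b) applies to both with the exponent $\delta/2$, where $\delta$ comes from Proposition \ref{trilinear}. We may also assume $1/p<b$, with $b$ as in the local theory.

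\subsection{Subdivision of time}
By the local theory, $\var_p(u;I,H^s)$ is finite for compact $I$ and continuous in the endpoints; see \cite[Chapter 5 and Appendix A]{FV}. Starting from $t_0=0$, choose consecutive intervals $I_j=[t_j,t_{j+1}]$ with $\var_p(u;I_j,H^s)=1$ for as long as this is possible.

On $I_j$, a dyadic piece of the wave nonlinearity contributes $O(\mu L^\epsilon\lambda^{-1-s}\lambda_{\min}^{1/2-s})$ to the variation of $N_\mu$, by Proposition \ref{trilinear} and Lemma \ref{steps}. Therefore
\begin{equation}\label{eq:wave}
\var_p(N_\mu;I_j,L^2)\lesssim\min\{\mu^{1-\epsilon},\mu^{\epsilon-s}\}.
\end{equation}

Suppose that there are only finitely many $I_j$. Then $u$ has finite $p$-variation on $[0,\infty)$, and \eqref{eq:wave} holds there. So the profile converges in $H^s\times L^2$, and $N-e^{-itD}N_0$ is bounded in $H^\beta$ for $\beta<s-\epsilon$. Test the Schr\"odinger equation against a free wave at frequency $\lambda'$. Use the last assertion of Proposition \ref{trilinear} when $u$ has frequency $\ll\lambda'$, and the first one otherwise. Since $\|P_\mu N_0\|_2\lesssim\mu^\sigma$, we get
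\[
\lambda'\sup_t\|(u(t)-e^{it\Delta}u_0)_{\lambda'}\|_2\lesssim(\lambda')^{-\epsilon}+\sum_{\mu\approx\lambda'}\|P_\mu N_0\|_2 .
\]
This is square summable, so the profile of $u$ converges in $H^1$. As $s<1$ is arbitrary, it remains to prove that \emph{if there are infinitely many $I_j$, then \eqref{eq:mean} fails}. We assume from now on that there are infinitely many.

\subsection{Low frequencies}
Let $\bar\mu$ be a small dyadic number. For $\mu<\bar\mu$, call $j$ \emph{$\mu$-bad} if $\cS_\mu(e^{-i(t-t_j)D}N(t_j);I_j)>\mu^\gamma$.

\begin{lem}\label{bad}
Let $\mu<\bar\mu$.
\begin{enumerate}[(a)]
\item Among any $\mu^{-1/2}$ consecutive indices, $O(\mu^{-1/100})$ are $\mu$-bad. No index $j\le\mu^{-1/2}$ is $\mu$-bad.
\item Any time interval of length $W_\mu$ contains $t_j$ for $O(\mu^{-1/100})$ indices which are $\mu$-bad. No index with $t_j\le W_\mu$ is $\mu$-bad.
\end{enumerate}
\end{lem}
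\begin{proof}
Compare the free wave issued from $t_j$ with the one issued from the beginning of the block of indices, or of the time interval. In (a) the difference has $\cS_\mu\lesssim\mu^{1/2-2\epsilon}$, by \eqref{eq:wave} and \eqref{eq:Striv}. In (b) it has $\cS_\mu\lesssim\mu^{\gamma_0}$, by Proposition \ref{low}(b). Both bounds are less than $\frac12\mu^\gamma$ when $\bar\mu$ is small. Now apply Proposition \ref{low}(a), and note that $\cS_\mu(e^{-itD}N_0;\R)\lesssim\mu^{\sigma-\epsilon}$. After decreasing $\gamma$ so that $\gamma<\sigma/2$, this too is less than $\frac12\mu^\gamma$.
\end{proof}

Let $\mu_j$ be the smallest $\mu$ for which $j$ is $\mu$-bad, and put $\mu_j=\bar\mu$ if there is none. For a free Schr\"odinger wave $\psi$, let $\|\psi\|_{*,I}$ be the supremum of $L^{-2}\fc_b(1_I\psi_{\lambda_k})$ over all dyadic frequencies, all triples, and $k=1,2$. The kernel of $P_Be^{it\Delta}$ is $O(\ell/|t|)$ for a near triple, and $|B|^{-1/2}\ell\lesssim AL^2$. Using the standard dispersive estimate for the far part, we obtain
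\begin{equation}\label{eq:star}
\|\psi\|_{*,I}\lesssim\|\psi(t')\|_1/\operatorname{dist}(t',I)\qquad\text{for every }t'.
\end{equation}

\begin{lem}\label{persist}
We have $\var_{p_0}(u;I_j,H^s)\lesssim\mu_j^{-1}$. If $\psi$ is a free Schr\"odinger wave with $\|\psi\|_2\lesssim1$ and $I=[t',t'']\subset I_j$, then
\[
\big|\lb u,\psi\rb(t'')-\lb u,\psi\rb(t')\big|\lesssim\mu_j^{-1}\|\psi\|_{*,I}^\delta .
\]
\end{lem}
\begin{proof}
Let $w$ be a step solution on $I_j$, normalized in $H^{-s}$. We have $2\int\lb nu,w\rb dt=\Lambda(N,w,u)+\overline{\Lambda(N,u,w)}$. Consider a dyadic piece, and let $\fc$ be the largest concentration of the corresponding piece of $\lb D\rb^{-s}w$. By Proposition \ref{trilinear} and Lemma \ref{steps}(a), the piece is $O(L^\epsilon\lambda^{s-1}\fc^\delta)$. If $\mu<\mu_j$, it is also $O(\mu^\gamma)$, by the definition of $\mu_j$ and by \eqref{eq:wave}. Taking a geometric mean in that case, we find that every piece is
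\begin{equation}\label{eq:piece}
O\big(\mu_j^{-1}L^{-\epsilon}\fc^{\delta/2}\big).
\end{equation}
Sum over the pieces. The first assertion follows from Lemma \ref{steps}(b). The second follows, with a smaller $\delta$, from $\fc\lesssim\min\{1,L^2\|\psi\|_{*,I}\}$.
\end{proof}

\subsection{Beams}
A \emph{frame} consists of a number $\theta$ and Euclidean coordinates $x=(x_1,y)\in\R\times\R^2$, with arbitrary origin. For $k\in\R$ it defines the unitary map
\[
\cT_k\varphi(x)=\theta^2e^{ikx_1}\varphi(\theta^2x_1,\theta y).
\]

\begin{lem}\label{bubble}
Fix $\mu_0>0$. For every $j$ with $\mu_j\geq\mu_0$ there are a time $\tau_j\in I_j$, a frame with parameter $\theta_j$, a number $k^j=O(1)$, and a function $\varphi_j$ in a fixed bounded set of Schwartz functions, such that
\[
|\lb u(\tau_j),\cT_{k^j}\varphi_j\rb|\gtrsim1,\qquad|I_j|\gtrsim\theta_j^{-2},\qquad\theta_j\lesssim\|u(\tau_j)\|_4 .
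\]
\end{lem}
\begin{proof}
The $p$-variation of $u$ on $I_j$ is $1$ and its $p_0$-variation is bounded. So the profile has oscillation $\gtrsim1$ in $H^s$, and hence in $L^2$, because $u$ is bounded in $H^1$. Let $\psi$ be the free wave whose profile is the corresponding increment, taken over $[t',t'']\subset I_j$. By Lemma \ref{persist}, $\|\psi\|_{*,[t',t'']}\gtrsim1$.

Thus there are a box $B$ with $L,A\lesssim1$ and a time $\tau\in[t',t'']$ such that $|\lb\psi,\varphi\rb|\geq c$, where $\varphi$ is the free wave equal at time $\tau$ to a translate of the kernel of $|B|^{-1/2}P_BP_{\lambda_k}$. In other words, $\lb u,\varphi\rb$ changes by at least $c$ on $[t',t'']$. Since $\|\varphi(\tau)\|_1\lesssim\theta^{-2}$, Lemma \ref{persist} and \eqref{eq:star} show that half of this change occurs while $|t-\tau|\le C\theta^{-2}$. This gives $\tau_j$. It also gives the bound on $|I_j|$, because $|\frac d{dt}\lb u,\varphi\rb|\le\|nu\|_1\|\varphi\|_\infty\lesssim\theta^2$.

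The box lies within $O(\theta)$ of the line through the origin parallel to its axis. So $\varphi(\tau_j)$ has the required form. The last inequality follows from $\|\cT_k\varphi_j\|_{4/3}\lesssim\theta^{-1}$.
\end{proof}

A beam with momentum $k$ resonates with beams of momenta $\pm1-k$ along the same line. Repeating this produces a ladder. For $l\in\Z$ put
\[
k_l=(-1)^l(k-l),\qquad\varrho_l=|k_l-k_{l+1}|=|2k-2l-1| .
\]
Label the elements of $\{l,l+1\}$ as $l^\pm$, so that $2k_{l^\pm}=(-1)^l(1\pm\varrho_l)$. Then $k_{l^+}-k_{l^-}=(-1)^l\varrho_l$ and $k_{l^+}^2-k_{l^-}^2=\varrho_l$. If some $\varrho_l$ vanishes, we cut the ladder between $l$ and $l+1$ and keep the half containing the index $0$. The $k_l$ are then distinct, and so are the $(-1)^l\varrho_l$. Thin beams are governed by the following system in the variables $(t,z,y)\in\R\times\R\times\R^2$:
\begin{equation}\label{eq:chain}
\begin{aligned}
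i(\partial_t+2k_l\partial_z)a_l+\Delta_ya_l&=\tfrac12\sum_{h:\,h^+=l}\nu_ha_{h^-}+\tfrac12\sum_{h:\,h^-=l}\bar\nu_ha_{h^+},\\
i(\partial_t+(-1)^l\partial_z)\nu_l+\tfrac1{2\varrho_l}\Delta_y\nu_l&=\varrho_l\,a_{l^+}\bar a_{l^-}.
\end{aligned}
\end{equation}

\begin{lem}\label{chain}
Let $(a_l,\nu_l)$ be a weakly continuous solution of \eqref{eq:chain} on $[0,T_*)$ with
\[
\sum\|a_l\|_2^2\le M,\qquad\sum\big(k_l^2\|a_l\|_2^2+\|\nu_l\|_2^2\big)\le\cE,
\]
where $\cE$ and $M$ satisfy \eqref{eq:small}. Suppose that the profile of $(\lb k_l\rb^{1/2}a_l,\nu_l)$ has finite $p$-variation in $\ell^2L^2$ on compact intervals. Then, as $t\to T_*$, the profile of $(a_l)$ converges in $\ell^2L^2$ to a limit with the same norm as $(a_l(0))$.
\end{lem}
\begin{proof}
For a component $f$ with transport velocity $v$, and $2<q\le\infty$, put
\[
\|f\|_{(q)}=\|f(t,\zeta+vt,y)\|_{L^2_\zeta L^q_tL^{\tilde q}_y},\qquad1/q+1/\tilde q=1/2 .
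\]
The two-dimensional Strichartz estimates, applied for each $\zeta$, control $\|a_l\|_{(q)}$ and $\varrho_l^{-1/q}\|\nu_l\|_{(q)}$ by the data and the dual norms of the source. The velocities of $a_{l^+},a_{l^-},\nu_l$ differ pairwise by $\varrho_l$ or $2\varrho_l$. For three functions with these velocities,
\begin{equation}\label{eq:LW}
\|f_1f_2f_3\|_{L^1}\lesssim\varrho_l^{-1/2}\prod\|f_i\|_{(q_i)}\qquad\text{if }\sum1/q_i=1/2 .
\end{equation}
Indeed, after H\"older's inequality in $y$ this is a scalar inequality in $(t,z)$. For the exponents $(2,\infty,\infty)$ it follows from Cauchy-Schwarz and a change of variables, and the general case follows by interpolation.

There is at most one $l$ with $|k_l|<\frac14$, at most one with $\varrho_l<\frac14$, and these cannot both occur. Let $f$ be the corresponding $a_l$ or $\nu_l$, or $f=0$ if there is none. For an interval $J$, put $F(J)=\|1_Jf\|_{(5/2)}$ in the first case and $F(J)=\varrho_l^{-1/2}\|1_Jf\|_{(5/2)}$ in the second. Let $X(J)$ be the $\ell^2$ sum, over all other components and $q\in\{4,20,\infty\}$, of the norms $\lb k_l\rb^{1/2}\|1_Ja_l\|_{(q)}$ and $\varrho_l^{-1/q}\|1_J\nu_l\|_{(q)}$. Let $Y(J)$ be the part of this sum with $q=4$. By Lemma \ref{steps}(a) these are finite for compact $J$, and $F$ and $Y$ are continuous in the endpoints.

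Use \eqref{eq:LW} with exponents $(\frac52,20,20)$ for the interactions involving $f$. For the others use $(\infty,4,4)$, with $\infty$ on the sound wave. This gives
\[
X\lesssim\cE^{1/2}+(F+Y)X .
\]
By continuity, $X(J)\lesssim\cE^{1/2}$ whenever $F(J)\le\eta$, where $\eta$ is a small absolute constant.

Suppose that there are $K$ consecutive intervals with $F=\eta$. By Minkowski's inequality, $F\geq\eta K^{2/5}$ on their union. The equation for $f$ therefore gives
\[
\eta K^{2/5}\lesssim\Gamma+K\Gamma',
\]
where $(\Gamma,\Gamma')=(M^{1/2},\cE)$ in the first case and $(\Gamma,\Gamma')=(\varrho_l^{-1/10}\cE^{1/2},\varrho_l^{4/5}\cE)$ in the second. In both cases $\lb\Gamma\rb^{3/2}\Gamma'\lesssim\epsilon_0$. For small $\epsilon_0$, the inequality fails when $K\approx C\lb\Gamma\rb^{5/2}$. So all the norms are finite on $[0,T_*)$, and the Duhamel integrals converge. The cubic terms in the identities for $\|a_l\|_2^2$ converge absolutely and cancel in pairs, so $\sum\|a_l\|_2^2$ is constant.
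\end{proof}

\begin{prop}\label{runs}
There are $K_0$ and $\delta_0>0$ such that the following holds. If $K\geq K_0$ consecutive indices all satisfy $\mu_j\geq K^{-20}$, then $\|u(t)\|_4\geq\delta_0$ at some time in one of the corresponding intervals.
\end{prop}
\begin{proof}
If not, there is a sequence of such blocks of indices with $K\to\infty$ on which $\sup\|u\|_4\to0$. All limits below are taken along subsequences of this sequence.

\smallskip
\emph{Step 1: choice of an index.} By Lemma \ref{bad}(a), the mean of $\mu_j^{-1/100}$ over a block is
\[
\lesssim1+\sum_{K^{-20}\le\mu\le1}\mu^{-1/50}\big(\mu^{1/2}+K^{-1}\big)\lesssim1 .
\]
By Chebyshev's inequality, at least $K/4$ indices $j$ in the first half of the block satisfy
\begin{equation}\label{eq:tempered}
\mu_{j+d}^{-1/100}\le C2^d\qquad(0\le d\le K/2).
\end{equation}
Apply Lemma \ref{bubble} to these indices. The $\theta_j$ tend to zero uniformly.

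Take a countable dense set of unit vectors $\psi\in L^2$ with $\hat\psi\in C_c^\infty$. List the pairs $(l,\psi)$, $l\in\Z$, as a sequence $(l_m,\psi^m)$ in which each pair occurs infinitely often. Let $\psi_j^m$ be the free wave equal to $\cT_{k_{l_m}}\psi^m$ at time $\tau_j$, where the frame is that of $j$ and the ladder starts from $k^j$.

We have $|\lb\psi_j^m,\psi_{j'}^m\rb|\lesssim_m(\theta_j/\theta_{j'})^2$ from the Fourier supports. We also have $|\lb\psi_j^m,\psi_{j'}^m\rb|\lesssim_m\theta_j^{-2}|\tau_j-\tau_{j'}|^{-1}$ from dispersion in $y$. Since $|I_j|\gtrsim\theta_j^{-2}$, for given $j$ and $\eta$ only $O_{m,\eta}(1)$ of these inner products exceed $\eta$. Consequently, at any one time there are at most $C_m$ indices $j$ with $|\lb u,\psi_j^m\rb|\geq1/m$.

Let $G_m$ be the set of our indices $j$ such that
\[
|\lb u,\psi_j^m\rb(t_{j+d})|\geq1/m\qquad\text{for }m\le d\le m+2^{m+5}C_m .
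\]
Any $2^{m+5}C_m$ consecutive indices contain at most $C_m$ elements of $G_m$. So $G_m$ has at most $2^{-m-4}K$ elements once $K$ is large. We can therefore choose one index $j$ from each block so that \eqref{eq:tempered} holds and, for every fixed $m$, eventually $j\notin G_m$.

\smallskip
\emph{Step 2: the limit.} We use the frame of the chosen index, write $\theta=\theta_j$, and rescale time as $\tau_j+\theta^{-2}t$. We may assume that $k^j\to k$ and $\theta^2(t_{j+d}-\tau_j)\to T_d\in[0,\infty]$ for all $d\geq1$. Put $T_*=\sup T_d$. With the ladder starting from $k^j$, consider
\[
e^{ik_l^2\theta^{-2}t}\,\cT_{k_l}^{-1}u(\tau_j+\theta^{-2}t),\qquad e^{i\varrho_l\theta^{-2}t}\,\cT_{(-1)^l\varrho_l}^{-1}N(\tau_j+\theta^{-2}t).
\]
They are weakly equicontinuous, because $nu$ and $|u|^2$ are bounded in $L^1$. So they converge weakly for all $t$ to functions $a_l$ and $\nu_l$. By Lemma \ref{bubble}, $a_0(0)\neq0$. Distinct components live at distinct frequencies. Hence Bessel's inequality and \eqref{eq:wave} give the bounds required in Lemma \ref{chain} on $[0,T_*)$.

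We check \eqref{eq:chain} on a compact interval in $[0,T_*)$, which meets boundedly many $I_{j+d}$. Test the Schr\"odinger equation against the free wave $\psi$ with data $\cT_{k_l}\psi^m$. By \eqref{eq:piece} and \eqref{eq:tempered}, dyadic pieces with large $L$ contribute uniformly little. By Proposition \ref{trilinear}, so do the triples with small $\fc_b(\psi)$.

For the other triples, $A\lesssim1$, and the box meets the support of $\hat\psi$. By (D3) its scale is comparable to $\theta$, and $\omega=\pm e_1+O(\theta)$. Since $\varsigma=O(\theta^2)$, formula \eqref{eq:res} places $B_0$ in a box of size $H\theta^2\times H\theta\times H\theta$ around $(-1)^h\varrho_he_1$, where $H$ depends only on the accuracy. Here $h^+=l$ if $\psi$ is in position $1$, and $h^-=l$ if it is in position $2$.

So, with an error which tends to zero as $H\to\infty$, we may localize $N$ smoothly to such boxes. This localizes $u$ near the neighboring point of the ladder. After rescaling, the time oscillations cancel exactly, the localized functions converge locally uniformly, and $\psi$ converges in the Schwartz class. Passing to the limit, and then letting $H\to\infty$, gives the first equation of \eqref{eq:chain}. The second is obtained in the same way, with the test wave in position $0$ and $u$ localized in position $1$.

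\smallskip
\emph{Step 3: radiation.} By Lemma \ref{chain}, some $a_l$ has a nonzero limiting profile as $t\to T_*$. (If $T_*=0$, take $a_0(0)$.) Choose $\psi$ in our countable set whose inner product with this profile has modulus $2c>0$, and let $\psi_j$ be the corresponding free wave. We claim that
\[
\liminf|\lb u,\psi_j\rb(t_{j+d})|\geq c\qquad\text{for all large fixed }d .
\]
If all $T_d$ are finite, this follows from weak convergence at the times $T_d$. If $T_d=\infty$, it follows from weak convergence at a large time $T$. Indeed, by Lemma \ref{persist}, \eqref{eq:star} and \eqref{eq:tempered}, the inner product changes by $O_d(T^{-\delta})$ between $\tau_j+\theta^{-2}T$ and $t_{j+d}$. So for a suitable $m$ we eventually have $j\in G_m$, which contradicts Step 1.
\end{proof}

\subsection{The time between concentrations}

\begin{lem}\label{gap}
Suppose that $\|u(t_*)\|_4\geq\delta_0$, and that $[t_*-T,t_*]\subset[0,\infty)$ meets $K$ intervals $I_j$, all with $\mu_j\geq\mu$. Then $T\le(CK/\mu)^{CK}$.
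\end{lem}
\begin{proof}
Since $u$ is bounded in $H^1$, there is a translate $\phi$ of a fixed Schwartz function with $\|\phi\|_2=1$ and $|\lb u(t_*),\phi\rb|\geq4c$. Let $w$ solve $iw_t+\Delta w=nw$ with $w(t_*)=\phi$. As $n\in L^\infty_tL^2_x$ is real, this flow is unitary \cite{Ya}, and $\lb u,w\rb$ is constant.

Let $H\geq2$. In each $I_j$ there are at most $c^{-p}$ disjoint intervals on which the profile of $u$ oscillates by more than $c$ in $L^2$. So for some $R=H^i$ with $i\le CK$, it oscillates by at most $c$ on $[t_*-HR,t_*-R]$, unless $T\le H^{CK}$. Let $\psi$ be the free wave equal to $w$ at time $t_*-R$. Then
\[
\psi(t)=e^{i(t-t_*)\Delta}\phi+i\int_{t_*-R}^{t_*}e^{i(t-t')\Delta}(nw)(t')\,dt',\qquad\|nw\|_1\lesssim1 .
\]
For $t\le t_*-HR$ this gives $\|\psi(t)\|_\infty\lesssim R(t_*-t)^{-3/2}$. By \eqref{eq:star} it also gives $\|\psi\|_{*,[0,t_*-HR]}\lesssim1/H$.

At time $t_*-HR$ we have $|\lb u,\psi\rb|\geq3c$. By Lemma \ref{persist}, this quantity changes by $O(K\mu^{-1}H^{-\delta})$ on $[t_*-T,t_*-HR]$, which is less than $c$ if $H=(CK/\mu)^{1/\delta}$. On $[0,t_*-T]$ it changes by at most $\int\|nu\|_1\|\psi\|_\infty\,dt\lesssim RT^{-1/2}$. If $T\geq CR^2$, we conclude that $|\lb u_0,\psi(0)\rb|\geq c$. But $\|\psi(0)\|_2=1$ and $\|\psi(0)\|_\infty\lesssim RT^{-3/2}$, so this is impossible for large $C$.
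\end{proof}

We can now finish the proof of Theorem \ref{criterion}. Let $\mathcal Z=\{t:\|u(t)\|_4\geq\delta_0\}$. By Lemma \ref{bad}(a), the indices $K\le j<2K$ satisfy $\mu_j\geq K^{-20}$ when $K$ is large. So $\mathcal Z$ is unbounded, by Proposition \ref{runs}.

Call the components of $[0,\infty)\setminus\mathcal Z$ \emph{gaps}. Label each gap by the least $\mu_j$ among the intervals which meet it. By Proposition \ref{runs}, a gap with label $\mu$ meets $O(\mu^{-1/20})$ intervals. By Lemma \ref{gap} its length is at most $T_\mu:=C\exp(\mu^{-1/15})$.

The map $t\mapsto u(t)$ is uniformly continuous in $L^4$, and $\|u\|_{L^{8/3}(I_j;L^4)}\lesssim1$ by Lemma \ref{steps}(a) and Strichartz' estimate. So $\mathcal Z\cap I_j$ is covered by $O(1)$ unit intervals, and $I_j$ meets $O(1)$ gaps of length at least $1$.

Let $\mu$ be small, and consider a gap with label $\mu$ which meets $[0,T]$. It meets a $\mu$-bad interval $I_j$, and $2T_\mu\le W_\mu\le t_j\le T+T_\mu$. Hence $W_\mu\le t_j\le2T$. By Lemma \ref{bad}(b), the total length of those gaps of this kind which are longer than $1$ is
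\[
\lesssim\mu^{-1/100}\,T_\mu\,T/W_\mu .
\]
For a suitable $\mu_0$, the sum over $\mu<\mu_0$ is at most $T/2$. All other gaps have bounded length. So a bounded neighborhood of $\mathcal Z$ covers half of $[0,T]$ for every $T$. By uniform continuity, \eqref{eq:mean} fails. \qed

\section{Proof of Theorem \ref{main}}\label{wellProof}

After rescaling, $\alpha=1$ and $E\le1/\alpha_0$. We may assume that $M>0$. Put $E_*=\|Q\|_2^4/M$, so that $E<E_*$. The sharp Gagliardo-Nirenberg inequality \cite{We} says that
\begin{equation}\label{eq:GN}
\|f\|_2^2\le M,\quad\|\nabla f\|_2^2=3\kappa^2E_*\quad\Longrightarrow\quad\|f\|_4^4\le4\kappa^3E_* .
\end{equation}
Taking $f=u(t)$, we get $E\geq(3\kappa^2-2\kappa^3)E_*+\frac12\|N+|u|^2\|_2^2$. By \eqref{eq:well}, $\kappa<1$ initially, so $\kappa$ stays below a constant less than $1$. It follows that the solution is global and that $\cE\lesssim E$, with the supremum in \eqref{eq:small} taken over $\R$. Hence $\cE(1+M)^{3/4}\lesssim E+E^{1/4}$, and \eqref{eq:small} holds if $\alpha_0$ is large. By Theorem \ref{criterion} and time reversal, it suffices to prove \eqref{eq:mean}. Suppose that it fails.

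\subsection{An invariant measure}
Write $U=(u,N)$. Let $\mathcal K$ be the weak closure in $H^1\times L^2$ of all space-time translates of $U$. It is compact and metrizable. By uniqueness of weak solutions, the flow acts continuously on it.

Every element $U'$ of $\mathcal K$ has mass at most $M$, has $\kappa<1$, and obeys the bound by $\cE$. Its energy is at most $E$. Indeed, if translates $U_m$ converge weakly to $U'$, then $E=E(U')+E(U_m-U')+o(1)$, and $E(U_m-U')\geq0$ for large $m$ by \eqref{eq:GN}.

The set $\mathcal K^*=\{U'\in\mathcal K:u'\neq0\}$ is locally compact. For $F\in C_c(\mathcal K^*)$, the integral $\int F(U(t,\cdot+x))\,dx$ is bounded in $t$, by conservation of mass. Its means over $[0,T]$ converge, along a subsequence, to $\int F\,d\mathfrak m$ for a Radon measure $\mathfrak m$. This measure is invariant under translations and under the flow. It is nonzero because \eqref{eq:mean} fails.

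Let $X(U')\in\R^3$ be the point whose coordinates are the least medians of the marginals of $|u'|^2$. Centering at $X$ identifies $\mathcal K^*$ with $\mathcal K_0\times\R^3$, where $\mathcal K_0=\{X=0\}$. Translation invariance gives $\mathfrak m=\mathfrak m_0\otimes dx$, and $\mathfrak m_0$ is invariant under the centered flow. By Fatou's lemma,
\[
\int\|u'\|_2^2\,d\mathfrak m_0=\int\!\!\int_{[0,1]^3}|u'|^2\,dx\,d\mathfrak m\le M .
\]
So $\|u'\|_2^2\,d\mathfrak m_0$ is a finite invariant measure. Let $\mathbb P$ be an ergodic component of its normalization, with expectation $\mathbb E$.

From now on $(u,N)$ denotes a solution with $\mathbb P$-typical data, $M'$ its mass, and $X(t)$ its center. Weak and strong Borel sets coincide, so there are strongly compact sets $\cC$ with $\mathbb P(\cC)$ arbitrarily close to $1$. Call $t$ a \emph{$\cC$-time} if the centered state at time $t$ belongs to $\cC$. By Birkhoff's theorem, such times have density $\mathbb P(\cC)$ in both directions. Put $\mathbf c=\frac2{M'}\,\mathbb E\,\im\int\bar u\nabla u\,dx$. Then
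\begin{equation}\label{eq:center}
X(t)=\mathbf ct+o(|t|)\qquad\text{along $\cC$-times.}
\end{equation}
To see this, fix a large $H$. By local conservation of mass, the $L^2$ norm of $u$ outside the ball of radius $H|t|$ is $o(1)+O(1/H)$ between the times $0$ and $t$. Now integrate $\partial_t|u|^2=-2\operatorname{div}\im(\bar u\nabla u)$ against $x$, cut off at radius $2H|t|$. By Birkhoff's theorem, $X(t)-\mathbf ct=o(|t|)+O(|t|/H)$.

We put $\phi=D^{-1}\im N$ and $v=\nabla\phi$. Then $n_t=-\operatorname{div}v$, $\phi_t=-n-|u|^2$, and $\|N\|_2^2=\|n\|_2^2+\|v\|_2^2$.

\subsection{The case $|\mathbf c|\le1$}
The momentum density $\mathbf p=\im(\bar u\nabla u)+nv$ satisfies $\partial_t\mathbf p_j+\partial_k\mathbf T_{jk}=0$, where
\[
\mathbf T_{jk}=2\re(\partial_j\bar u\,\partial_ku)+v_jv_k+\delta_{jk}\big(\tfrac12n^2-\tfrac12|v|^2+n|u|^2-\tfrac12\Delta|u|^2\big).
\]
Also $\partial_t(n\phi)+\operatorname{div}(\phi v)=|v|^2-n^2-n|u|^2$. Both identities extend to the energy space by approximation. Let $\chi$ be a cutoff equal to $1$ near the origin, let $T$ be a large $\cC$-time, and consider
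\[
\int\chi\Big(\frac{x-\mathbf ct}T\Big)\big((x-\mathbf ct)\cdot\mathbf p+n\phi\big)\,dx,\qquad0\le t\le T .
\]
By \eqref{eq:center} and Hardy's inequality, this is $o(T)$ at both endpoints. Its derivative is
\[
2\|\nabla u\|_2^2+\tfrac12\|N\|_2^2+2\int n|u|^2\,dx-\mathbf c\cdot\int\mathbf p\,dx,
\]
up to an error which is bounded at all times and is $o(1)$ at $\cC$-times. Let $T\to\infty$ and then $\mathbb P(\cC)\to1$. With $\tilde u=e^{-i\mathbf c\cdot x/2}u$ and $G=\|\nabla\tilde u\|_2^2>0$, the definition of $\mathbf c$ yields $\mathbb E\,\mathcal V=0$, where
\[
\mathcal V=2G+\tfrac12\|n\|_2^2+\tfrac12\|v\|_2^2-\int n\,\mathbf c\cdot v\,dx+2\int n|u|^2\,dx .
\]
We reach a contradiction by showing that $\mathcal V>0$.

Suppose first that $|\mathbf c|\le\frac12$. Write $\|n\|_2^2=4aE_*$ and $\|v\|_2^2=2b^2E_*$ with $b\geq0$. We may assume $a>0$. For $f$ as in \eqref{eq:GN},
\[
\Big|\int n|f|^2\,dx\Big|\le4a^{1/2}\kappa^{3/2}E_*\le\|\nabla f\|_2^2+a^2E_* .
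\]
Take $f=u$, for which $\kappa<1$. If $a\geq1$, the energy would be at least $(3\kappa^2-4\kappa^{3/2}+2)E_*\geq E_*$. So $a<1$, and $2a-a^2+b^2<1$ gives $b<1-a$. Now take $f=\tilde u$. Then
\[
\mathcal V/E_*\geq2a(1-a)+b^2-\sqrt{2a}\,b .
\]
This is positive. For $a\geq\frac12$ use $\sqrt{2a}\,b<2a(1-a)$, and for $a<\frac12$ use $\sqrt{2a}\,b\le b^2+a/2$.

Suppose next that $\frac12\le|\mathbf c|\le1$. The definition of $\mathbf c$ gives $M'\le16\cE$, and so $G\lesssim\cE$. Let $v_\perp$ be the component of $v$ orthogonal to $\mathbf c$. The quadratic part of $\mathcal V$ is at least $2G+\frac12\|n-\mathbf c\cdot v\|_2^2+\frac12\|v_\perp\|_2^2$. Integrating by parts, and using $\|\phi\|_6\lesssim\|v\|_2^{1/3}\|v_\perp\|_2^{2/3}$, we get
\begin{align*}
\Big|\int n|u|^2\,dx\Big|&\le\|n-\mathbf c\cdot v\|_2\|u\|_4^2+2\|\phi\|_6\|u\|_3\,G^{1/2}\\
&\lesssim\cE^{1/2}\big(\|n-\mathbf c\cdot v\|_2\,G^{1/2}+\|v_\perp\|_2^{2/3}G^{2/3}\big).
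\end{align*}
Hence $\mathcal V\geq G$ when $\alpha_0$ is large.

\subsection{The case $|\mathbf c|>1$}
Take a nonzero $f\geq0$ in $C_c^\infty(1,2)$, and define the free waves
\[
\Psi(t,x)=\frac{f(t+|x|)-f(t-|x|)}{|x|},\qquad\psi=\Delta\Psi=\partial_t^2\Psi .
\]
Since $|\mathbf c|>1$, each half of the line $x=\mathbf ct$ contributes $|\mathbf c|^{-1}\int f''(z)z^{-1}dz$ to the integral of $\psi$. Thus
\[
\int\psi(t,\mathbf ct)\,dt=\frac4{|\mathbf c|}\int\frac{f(z)}{z^3}\,dz=:\frac{4c_*}{M'}>0 .
\]
Write $\Psi_R=\Psi(\cdot/R)$ and $\psi_R=\psi(\cdot/R)$. The wave equation for $n$ gives
\[
\frac d{dt}\int(v\cdot\nabla\Psi_R-n\,\partial_t\Psi_R)\,dx=R^{-2}\int|u|^2\psi_R\,dx .
\]
The gradient of $\Psi_R$ is bounded in $L^2$ and tends to zero in $L^\infty$. So for fixed $R$ and $\cC$, and for $\cC$-times $T_-<t_0<T_+$,
\begin{equation}\label{eq:norad}
\int_{T_-}^{T_+}\!\!\int|u|^2\,\psi_R(t-t_0,x-X(t_0))\,dx\,dt\longrightarrow0\quad\text{uniformly as }|T_\pm-t_0|\to\infty .
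\end{equation}

Fix a small $\eta>0$. By \eqref{eq:center}, applied to sets $\cC$ of probability tending to $1$,
\[
\frac1R\int_{|t|\le R/\eta}\int|u|^2\psi_R\,dx\,dt\longrightarrow4c_*\qquad\text{almost surely as }R\to\infty .
\]
So we can find $\cC$, $R$ and a set $\mathcal G\subset\cC$ with $\mathbb P(\mathcal G)\geq\frac12$ on which this quantity is at least $2c_*$, and on which $|X(t)-\mathbf ct|\le\eta|t|+R$ for all $\cC$-times $t$.

Follow a typical solution. Call $t_0\in[0,T]$ \emph{good} if the centered state at time $t_0$ lies in $\mathcal G$. For large $T$ the good times have measure at least $T/3$, and there are $\cC$-times $T_-\in[-2T,-T]$ and $T_+\in[2T,3T]$. By \eqref{eq:norad}, for each good $t_0$ the times with $|t-t_0|\geq R/\eta$ must contribute at least $c_*R$ in absolute value. Writing $\tau=t-t_0$, and using the size and support of $\psi_R$, we get
\begin{equation}\label{eq:tail}
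c_*\lesssim\int_{T_-}^{T_+}\!\!\int|u(t,x)|^2\;\mathbf 1\big\{|\tau|\geq R/\eta,\ \big||x-X(t_0)|-|\tau|\big|\le2R\big\}\,\frac{dx\,dt}{|\tau|}.
\end{equation}

We integrate this over the good $t_0$. Fix $(t,x)$, and let $t_1$ be a good time whose distance from $t$ is within $R$ of the least possible. Then
\[
x-X(t_0)=x'+\mathbf c\tau+O(\eta|\tau|),\qquad x'=x-X(t_1)-\mathbf c(t-t_1).
\]
So the indicator forces $\big||x'/\tau+\mathbf c|-1\big|\lesssim\eta$. Since $|\mathbf c|>1$, this requires $|x'/\tau|\approx1$, and a line meets an $\eta$-neighborhood of the unit sphere in length $O(\eta^{1/2})$. The set of such $\tau$ therefore has measure $O(\eta^{1/2})$ for $d\tau/|\tau|$. Hence \eqref{eq:tail} gives $c_*T\lesssim M'\eta^{1/2}T$, with a constant depending only on $\mathbf c$ and $f$. This is false for small $\eta$, which proves Theorem \ref{main}. \qed

\section{Proof of Propositions \ref{trilinear} \& \ref{low}}\label{estimateProof}

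Let $N,u_1,u_2$ be step solutions with $[\,\cdot\,]\le1$. Linear and bilinear estimates for free waves in $L^q_t$, $q\geq2$, extend to step solutions by summing over the steps. Let $\sQ_{\le h}$ be a smooth projection of the profile to time frequencies at most $h$, and let $\sQ_{>h}=1-\sQ_{\le h}$. Then $\sQ_{\le h}f$ is an average of step solutions with the same norm. Translating the profile by $t$ changes it by $O(|t|^{1/2})$ in $L^2_{t,x}$, so
\begin{equation}\label{eq:mod}
\|\sQ_{>h}f\|_{L^2_{t,x}}\lesssim h^{-1/2}[f].
\end{equation}
If $|\Omega|\geq h$ on the Fourier supports, then $\Lambda$ is a sum of terms in which one factor carries $\sQ_{>h/10}$. Thus $|\Lambda|$ is at most $Ch^{-1/2}$ times the largest constant in the bilinear $L^2_{t,x}$ estimates for the other two factors. We call this the \emph{modulation argument}.

\medskip
\noindent\underline{\textbf{CASE 1.} The far part.}
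Here $|\Omega|\gtrsim\mu\lambda$. Put $\nu=\min\{\mu,\lambda_{\min}\}$. Decompose all frequencies into cubes of side $c_0\nu$, and separate the cutoff as in (D1). One factor occupies $O(1)$ cubes, and the cubes of the other two are paired. On a cube, a Schr\"odinger wave satisfies $\|u\|_{L^2_tL^\infty_x}\lesssim\nu^{1/2}$, and every pair of factors contains such a wave. So the far part is
\[
O\big((\mu\lambda)^{-1/2}\nu^{1/2}\big)=O\big(\lambda^{-1}\lambda_{\min}^{1/2}\big).
\]
When $\lambda_{\min}\ll\lambda$ there is no near part, so this proves the last assertion of Proposition \ref{trilinear}.

Up to factors $L^C$, the factor with high modulation lies in $L^2_{t,x}$, a Schr\"odinger factor lies in $L^{10/3}_{t,x}$, a sound wave lies in $L^4_{t,x}$, and all the projections are bounded on $L^\infty_{t,x}$. Since $\frac12+\frac3{10}+\frac14>1$, H\"older's inequality shows that the far part is also $O(L^C\fc_b(f_k)^\delta)$ for each $k$.

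\medskip
\noindent\underline{\textbf{CASE 2.} One near triple.}
By (D1), we may estimate $\Lambda$ itself on functions with Fourier supports in $B_0,B_1,B_2$. Use coordinates $x=(x_1,y)$ along the axis, and put
\[
T_0=(\lambda\mu\theta^2)^{-1},\qquad\Theta=1+\lambda/\mu .
\]
Then $\Theta T_0\approx r^{-2}$, and both $|\Omega|$ and $\ell\mu$ are $O(A/T_0)$.

The $x_1$ frequencies of $u_1$ and $u_2$ differ by about $\mu$. The one-dimensional bilinear estimate with values in $L^2_y$, followed by Bernstein's inequality, gives
\begin{equation}\label{eq:E1}
\big\|\,\|u_1\|_{L^2_y}\|u_2\|_{L^2_y}\big\|_{L^2_{t,x_1}}\lesssim\mu^{-1/2},\qquad\|u_1\bar u_2\|_{L^2_{t,x}}^2\lesssim\frac{r^2}\mu=\frac1{\lambda T_0}.
\end{equation}
A Galilean transformation in $y$ makes the $y$ frequencies of $u_1$ and $u_2$ of size $O(r)$. Expanding $e^{it\Delta_y}$ in a power series, and applying the one-dimensional estimate for each $y$, we then obtain
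\begin{equation}\label{eq:E2}
\|u_1\bar u_2\|_{L^2(J;L^1_yL^2_{x_1})}\lesssim\mu^{-1/2}\qquad\text{if }|J|\lesssim r^{-2}.
\end{equation}
For fixed $\xi_1\approx\mu$, the kernel in $y$ of $e^{-itD}$ on $B_0$ is $O(\min\{r^2,\mu/|t|\})$, by stationary phase. Plancherel's theorem in $x_1$ and a $TT^*$ argument give
\begin{equation}\label{eq:E3}
\|N\|_{L^q_tL^\infty_yL^2_{x_1}}\lesssim r(\mu/r^2)^{1/q},\qquad q>2 .
\end{equation}
Combining the case $q=4$ with the one-dimensional $L^4_tL^\infty_{x_1}$ Strichartz estimate yields
\begin{equation}\label{eq:E4}
\|Nu_j\|_{L^2_{t,x}}^2\lesssim\mu^{1/2}r .
\end{equation}

The key lemma says that sound waves emitted at distant times are almost orthogonal. For a smooth $\phi$ supported in $\{\frac12\le|w|\le2\}$ and $T\geq T_0$, put
\[
\cB_T(G,G')=\iint\phi\Big(\frac{t-t'}T\Big)\lb e^{itD}G(t),e^{it'D}G'(t')\rb\,dt\,dt' .
\]

\begin{lem}\label{longrange}
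Let $G=u_1\bar u_2$ and $G'=u_1'\bar u_2'$ be products of normalized step solutions in $B_1$ and $B_2$. Let $\sigma(t)$ be a step function with $|\sigma|\le1$, and put $\mathcal L=\log(LAT/T_0)$.
\begin{enumerate}[(a)]
\item If $\sigma$ has $O(1)$ jumps in each interval of length $T$, then $|\cB_T(\sigma G,\sigma G')|\lesssim\mathcal L^6\lambda^{-1}$.
\item If $\sigma$ has at most $J\geq1$ jumps in each interval of length $\Theta T$, then
\[
|\cB_T(\sigma G,\sigma G')|\lesssim\mathcal L^6J^2\lambda^C(T/T_0)^{-1/2}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Step 1: reduction to free waves.} Let $T'=T$ in (a) and $T'=\Theta T$ in (b). Put $\Upsilon=T/T_0$ and $H=A\Upsilon^4/T_0$. Call a function $\chi(t)e^{i\tau t}$ \emph{slow} if $|\chi|\le1$ and $\hat\chi$ is supported in $[-C/T',C/T']$.

By \eqref{eq:mod} and Bernstein's inequality, replacing $u_j$ by $\sQ_{\le H}u_j$ changes $G$ by $O((\ell r^2/H)^{1/2})$ in $L^2$. By \eqref{eq:E1}, this changes $\cB_T$ by $O(\lambda^{-1}\Upsilon^{-1})$. With independent random signs $\varepsilon_I$, a step solution is the expectation of $(\sum\varepsilon_I1_I)(\sum\varepsilon_If_I)$. So $\sQ_{\le1/T'}u_j$ is an average of slow functions times free waves. By \eqref{eq:mod} and Fourier inversion in time, so is each dyadic modulation piece between $1/T'$ and $H$. There are $O(\mathcal L)$ of these.

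Next decompose $\sigma$ into pieces with frequencies within $1/T'$ of $m/T'$, $m\in\Z$. The $m$-th piece is $O(J/\lb m\rb)$ times a slow function, with $J=1$ in (a). The sum of the pieces with $|m|\gg HT'$ is bounded and moves the time frequencies of $e^{itD}G$ beyond $H$. Its contribution is negligible, because $\hat\phi(T\,\cdot)$ decays rapidly. At the cost of $\mathcal L^6J^2$, we may thus assume that all four waves are free and that the two factors $\sigma$ are slow functions.

\smallskip
\emph{Step 2: a change of variables.} Put $F=e^{itD}G$ and $F'=e^{itD}G'$. Then $\lb F(t),F'(t')\rb$ is a multiple of
\[
\int\hat u_1(\eta+\xi)\,\overline{\hat u_2(\eta)}\,\overline{\hat u_1'(\eta'+\xi)}\,\hat u_2'(\eta')\,e^{-it\Omega+it'\Omega'}\,d\xi\,d\eta\,d\eta',
\]
where $\Omega$ and $\Omega'$ are the resonance functions of the two pairs. Introduce
\[
P=\xi+\eta+\eta',\qquad a=\xi+\eta-\eta',\qquad a'=\xi-\eta+\eta' .
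\]
The product $\hat u_1(\eta+\xi)\hat u_2'(\eta')$ depends only on $(P,a)$, and $\hat u_1'(\eta'+\xi)\hat u_2(\eta)$ depends only on $(P,a')$. With $h=|a|^2/2$, $h'=|a'|^2/2$ and $\xi=(a+a')/2$, we have
\[
\Omega-\Omega'=h-h',\qquad\tfrac12(\Omega+\Omega')=P\cdot\xi-|\xi|=:S/T_0 .
\]
Parametrize $a=(\sqrt{2h-r^2|z|^2},rz)$ with $z\in\R^2$, and likewise $a'$. Then $|z|,|z'|\lesssim c_0$ and $h,h'\approx\mu^2$. With $\bar t=(t+t')/2$,
\[
\lb F(t),F'(t')\rb=\frac1{\lambda T_0}\int e^{-i\bar t(h-h')-i(t-t')S/T_0}\,\mathsf a\,\Phi(P,h,z)\,\overline{\Phi'(P,h',z')}\,dP\,dh\,dz\,dh'\,dz' .
\]
Here $\Phi$ and $\Phi'$ are bounded in $L^2$, and $\mathsf a$ is a smooth compactly supported function of $(z,z',h/\mu^2,h'/\mu^2)$.

We have $|P|\lesssim\lambda$, and the $y$ component $P_\perp$ has size $\approx\lambda\theta$. Direct differentiation gives
\begin{equation}\label{eq:curv}
\nabla_zS,\ \nabla_{z'}S=\frac{P_\perp}{2\lambda\theta}+O(c_0),\qquad\nabla_z\nabla_{z'}S=-\frac\mu{4\lambda|\xi|}\big(\mathrm{Id}+O(c_0)\big).
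\end{equation}
All derivatives of $S$ in $(z,z')$ of positive order are bounded. The functions $\partial_{h'}S/T_0$ and $\partial_{h'}^2S/T_0$ are $O(\lambda/\mu)$ and $O(\lambda/\mu^3)$, together with their $(z,z')$ derivatives.

\smallskip
\emph{Step 3: proof of (a).} Since $|\nabla_zS|\approx|\nabla_{z'}S|\approx1$, the kernel $\Upsilon\lb\Upsilon(S-S_0)\rb^{-2}$ defines a bounded operator on $L^2(\R^2)$ for every $S_0$, by Schur's test. Integration in $\bar t$ forces $h=h'$, and so
\[
\sup_{\tau_0}\int T\lb T(\tau-\tau_0)\rb^{-2}\|\hat F(\tau)\|_2^2\,d\tau\lesssim\lambda^{-1}.
\]
Multiplying $F$ by a slow function preserves this bound. Part (a) follows from Plancherel's theorem in time.

\smallskip
\emph{Step 4: proof of (b).} Put $w=(t-t')/T$, and expand $\chi(t)\bar\chi'(t')$ in a Fourier series in $w$. The coefficients decay rapidly, so we may replace this product by a bounded function $\chi(\bar t)$ with frequencies $O(1/T')$. For fixed $P$, the integration in $t$ and $t'$ produces the operator-valued kernel
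\[
\lambda^{-1}\,\hat\chi(h-h'-\tau_0)\,\mathcal R(h,h'),
\]
where $\mathcal R(h,h')$ acts on $L^2(\R^2)$ with kernel $\Upsilon\int e^{-i\Upsilon w(S-S_0)}\phi(w)\,\mathsf a\,dw$, and $\tau_0,S_0$ are constants.

We claim that $\|\mathcal R\|\lesssim\lambda^C\Upsilon^{-1/2}$. This is the standard bound for a Radon transform with nonvanishing rotational curvature \cite[Chapter XI, \S3]{St}, and we recall the proof. The kernel is negligible unless $|S-S_0|\lesssim c_0$ on the whole support. In that case, by \eqref{eq:curv}, the phase $ww'(S-S_0)$ has a mixed Hessian in $(w,z)$ and $(w',z')$ whose determinant has size $\approx1/\lambda$. By H\"ormander's theorem \cite[Chapter IX, \S1]{St}, applied on pieces of diameter $\lambda^{-C}$, an oscillatory integral operator on $L^2(\R^3)$ with this phase has norm $O(\lambda^C\Upsilon^{-3/2})$. Give it the amplitude $\phi(ww')\,\mathsf a$ times a bump in $w'$, and test it on functions independent of $w$ and $w'$. The claim follows.

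The derivatives $(\partial_{h'}/T')^i\mathcal R$, $i=1,2$, have the same form with bounded amplitudes, because $T'=\Theta T$. So they satisfy the same bound. Where $|h-h'-\tau_0|\lesssim1/T'$, we can therefore expand
\[
\mathcal R(h,h')=\sum_m\mathcal R_m(h)e^{icmT'h'},\qquad\sum_m\sup_h\|\mathcal R_m(h)\|\lesssim\lambda^C\Upsilon^{-1/2}.
\]
Convolution with $\hat\chi$ is bounded on $L^2$, since $\chi$ is bounded. Cauchy-Schwarz in $P$ finishes the proof.
\end{proof}

\begin{lem}\label{timeconc}
Let $u$ be a normalized free wave in one of $B_1,B_2$, and let $0<\eta<\frac12$. There is a union $Z$ of at most $\eta^{-C}$ intervals of length $r^{-2}$ such that
\[
\|u\bar v\|_{L^2(Z^c\times\R^3)}^2\le\eta^2r^2/\mu
\]
for every normalized free wave $v$ in the other box.
\end{lem}
\begin{proof}
After a Galilean transformation and a rescaling, $r=1$, $\mu\gtrsim1$, and the $y$ frequencies are $O(1)$. The function $U(t)=\|u(t)\|_{L^\infty_yL^2_{x_1}}$ is bounded and Lipschitz. It lies in $L^4$, by the two-dimensional Strichartz estimate. So $\{U\geq\kappa\}$ is covered by $\kappa^{-C}$ unit intervals. Mollify the indicator of the complement of the $\kappa^{-1}$-neighborhood of this set. We get a bounded function $w(t)$ with frequencies $O(1)$ such that $|w|U\lesssim\kappa$, and $w\geq\frac12$ outside $\kappa^{-C}$ unit intervals.

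Decompose $v=\sum P_mv$ into slabs of width $1/\mu$ in the $x_1$ frequency, centered at points $k_m$. The function $wu\overline{P_mv}$ has space-time Fourier support where $|\tau+\xi_1(\xi_1+2k_m)|\lesssim1$ and $|\xi_1|\approx\mu$. These sets have bounded overlap, so it suffices to treat one slab. By duality we must estimate
\[
\Big\|\int e^{-it\Delta}P_m(gwu)\,dt\Big\|_2^2,\qquad\|g\|_{L^2_{t,x}}=1 .
\]
Expand the square. By Bernstein's inequality in $x_1$, the times with $|t-t'|\le T$ contribute $O(T\mu^{-1}\kappa^2)$.

The kernel of $e^{it\Delta}P_m$ is $K_1(t,x_1)K_2(t,y)$, where $|K_2|\lesssim1/|t|$, and $K_1$ is a one-dimensional free wave in the slab with $\|K_1\|_2^2\lesssim1/\mu$. Consider two time intervals of length $T'$, with $|t-t'|\approx T'$. The corresponding quadratic form in $g$ has squared Hilbert-Schmidt norm at most a multiple of
\[
(T')^{-2}\cdot T'\cdot\sup_{t,x_1}\iint|K_1(t-t',x_1-x_1')|^2\|u(t',x_1')\|_{L^2_y}^2\,dx_1'\,dt'\lesssim(T'\mu^2)^{-1},
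\]
by the one-dimensional bilinear estimate. Summing over dyadic $T'\geq T$, we get the total bound $\mu^{-1}(T\kappa^2+T^{-1/2})$. Take $T=1/\kappa$ and $\kappa=c\eta^4$.
\end{proof}

For an interval $I$, put $\|N\|_{S(I)}=\mu^{-1/2}\sup_{|J|=r^{-2}}\|N\|_{L^2(I\cap J;L^\infty_yL^2_{x_1})}$.

\begin{lem}\label{box}
On a near triple the following estimates hold.
\begin{enumerate}[(i)]
\item $|\Lambda|\lesssim\min\{\lambda^{-1/2},A^{-1/4}\}\log^C(LA)$.
\item $|\Lambda|\lesssim(LA)^C\big(|B_k|^{-1/2}\|f_k\|_{L^\infty_{t,x}}\big)^\delta$ for each $k$.
\item If $N$ is a normalized free wave and $u_1,u_2$ are supported in $I$, then for $0<\eta<\frac12$,
\[
|\Lambda|\lesssim\lambda^C\log^C(LA)\,\eta^{1/6}+\eta^{-C}\|N\|_{S(I)}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Apply Cauchy-Schwarz over the steps $I$ of $N$, expand the squares, and decompose $|t-t'|$ dyadically. For any $G$ and $T_2\geq T_0$, this gives
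\begin{equation}\label{eq:TT}
\Big|\int\lb N,G\rb\,dt\Big|^2\le\sum_I\Big\|\int_Ie^{itD}G\,dt\Big\|_2^2\lesssim T_2\|G\|_{L^2}^2+\sum_{T\geq T_2}\sup_\sigma|\cB_T(\sigma G,\sigma G)| .
\end{equation}
Here $\sigma=\sum_{|I|\geq T/2}\pm1_I$, and we have averaged over the signs. If $N$ is free, then $\sigma=1$.

\emph{Proof of (i).} Take $G=u_1\bar u_2$ and $T_2=T_0$. By \eqref{eq:E1} and Lemma \ref{longrange}, with $J\approx\Theta$ in part (b), we get $|\Lambda|\lesssim\lambda^{-1/2}\log^C(LA)$.

For large $A$ we have $|\Omega|\approx A/T_0$, and we use the modulation argument. If $A\lambda\theta^2\ll\mu$, then by \eqref{eq:res} the $x_1$ velocities of all three waves differ by about $\mu$. So all three squared bilinear constants are $O(r^2/\mu)$, and $|\Lambda|^2\lesssim1/A$. Otherwise $\mu^{1/2}\lesssim(A\lambda)^{1/2}\theta$, and \eqref{eq:E1} and \eqref{eq:E4} give $|\Lambda|^2\lesssim A^{-1}+T_0A^{-1}\mu^{1/2}r\lesssim A^{-1/2}$.

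\emph{Removal of most times.} Let $K=\eta^{-C}\geq1/\eta$ be the number in Lemma \ref{timeconc}. Put $T_3=K^9T_0$, and divide $\R$ into grid intervals of length $T_1=\Theta T_3\approx K^9r^{-2}$. For each step of $u_j$, mark the grid intervals which meet, inside that step, the set given by Lemma \ref{timeconc}. Let $Z_j$ be the union of the marked intervals. Each step meets $O(K)$ grid intervals of $Z_j$. Hence
\begin{equation}\label{eq:Zj}
[1_{Z_j^c}u_j]^2+\sum_{J\subset Z_j}[1_Ju_j]^2\lesssim K,\qquad\int_{Z_j}\|u_j\|_2^2\,dt\lesssim KT_1,
\end{equation}
where $J$ runs over grid intervals. Put $Z=Z_1\cap Z_2$ and $G=1_{Z^c}u_1\bar u_2$. Then $\|G\|_{L^2}^2\lesssim\eta^2/(\lambda T_0)$.

Apply \eqref{eq:TT} with $T_2=T_0/\eta$, and use Lemma \ref{longrange}(b). For $T\le T_3$, the function $1_{Z^c}$ has $O(1)$ jumps in each interval of length $\Theta T$, and we include it in $\sigma$. For $T>T_3$, we write
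\[
G=(1_{Z_1^c}u_1)\,\bar u_2+(1_{Z_1}u_1)\,\overline{1_{Z_2^c}u_2},
\]
which costs a factor $K^2$ by \eqref{eq:Zj}. Summing over $T$, we find that the times outside $Z$ contribute
\[
O\big(\lambda^C\log^C(LA)\,\eta^{1/6}\big)
\]
to $\Lambda$ when $N$ is free. For a step solution $N$ there is an additional factor $\Theta$.

\emph{Proof of (iii).} By \eqref{eq:E2}, a grid interval $J$ contributes at most $K^C\|N\|_{S(I)}[1_Ju_1][1_Ju_2]$. Sum over $J\subset Z$ using \eqref{eq:Zj}.

\emph{Proof of (ii).} Up to factors $(LAK)^C$, we have $|B_k|^{1/2}=\theta^2$ and $\int_Z\|u_j\|_2^2\,dt\le\theta^{-2}$. By \eqref{eq:E3} and Bernstein's inequality, we also have $\|N\|_{L^4_tL^\infty_x}\le\theta^{3/2}$ up to such factors. At each time, $|\lb N,u_1\bar u_2\rb|$ is bounded by each of
\[
\|N\|_\infty\|u_1\|_2\|u_2\|_2\qquad\text{and}\qquad\|u_1\|_\infty^{1/3}\|N\|_\infty^{2/3}\|u_1\|_2^{2/3}\|u_2\|_2,
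\]
and by the second expression with $u_1$ and $u_2$ exchanged. By H\"older's inequality in time, $Z$ contributes at most $(LAK)^C(\theta^{-2}\|f_k\|_{L^\infty_{t,x}})^{1/3}$. Optimizing in $\eta$ gives (ii).
\end{proof}

\medskip
\noindent\underline{\textbf{Summation.} Proof of Proposition \ref{trilinear}.}
By Case 1 it remains to sum over near triples. Put $g_k=(\sum_I|\hat f_{k,I}|^2)^{1/2}$, so that $\|g_k\|_2\lesssim1$, and put
\[
\beta_b(f_k)=A^{-1}|B_k|^{-1/2}\int_{B_k}g_k\gtrsim\fc_b(f_k).
\]
Interpolating (i) and (ii) of Lemma \ref{box} gives, for each $k$,
\begin{equation}\label{eq:oneb}
|\Lambda_b|\lesssim L^CA^{-\delta}\,\fc_b(f_k)^\delta\,\|g_k\|_{L^2(B_k)}^{1-\delta}\prod_{i\neq k}\|g_i\|_{L^2(B_i)} .
\end{equation}

There are at most $(L/\eta)^C$ triples with $\beta_b(f_k)\geq\eta$. Indeed, suppose that there are $H$ of them. They all have $A\lesssim1/\eta$, and the sum of the functions $|B_k|^{-1/2}1_{B_k}$ has $L^2$ norm $\gtrsim H\eta$. By (D2) and (D3), each of these functions has inner product at least $c\eta^2$ with at most $(L/\eta)^C$ others. So $H^2\eta^2\lesssim H(L/\eta)^C+cH^2\eta^2$.

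Let $o$ be the exceptional position, and let $i,i'$ be the other two. Let $\cF_\theta$ be the set of triples in $\cF$ with parameter $\theta$. By \eqref{eq:oneb}, (D2) and Cauchy-Schwarz,
\begin{equation}\label{eq:onescale}
\sum_{b\in\cF_\theta}|\Lambda_b|\lesssim L^C\sup_{b\in\cF_\theta}\beta_b(f_k)^\delta
\end{equation}
for $k=o$. It follows for the other $k$, with a smaller $\delta$. To see this, use the case $k=o$ for the triples with $\beta_b(f_o)<\eta$, use \eqref{eq:oneb} for each of the remaining $(L/\eta)^C$ triples, and optimize in $\eta$.

To sum over $\theta$, decompose $f_k=\sum_{m\in\Z}f_k^m$ in frequency according to the decreasing rearrangement of $g_k$, as in \cite{KT}. The pieces have disjoint Fourier supports of measure at most $2^m$, on which $g_k\le c_{k,m}2^{-m/2}$, with $\sum_mc_{k,m}^2\lesssim1$. If $2^{m_\theta}=\theta^4$, then
\[
\beta_b(f_k^m)\lesssim L^Cc_{k,m}2^{-|m-m_\theta|/2}.
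\]
So \eqref{eq:onescale} gives
\begin{equation}\label{eq:levels}
\sum_{b\in\cF_\theta}|\Lambda_b(f_o,f_i^m,f_{i'}^{m'})|\lesssim L^Cc_{i,m}c_{i',m'}2^{-\delta|m-m_\theta|-\delta|m'-m_\theta|}\sup_{b\in\cF}\beta_b(f_o)^\delta,
\end{equation}
where the arguments are to be put in their proper order. Summing, we get $\sum_\cF|\Lambda_b|\lesssim L^C\sup_\cF\beta_b(f_o)^\delta$. Splitting once more according to whether $\beta_b(f_o)<\eta$, we obtain
\begin{equation}\label{eq:lossy}
\sum_{b\in\cF}|\Lambda_b|\lesssim L^C\sup_{b\in\cF}\fc_b(f_k)^\delta\qquad\text{for each }k .
\end{equation}

It remains to reduce the loss $L^C$. Given $\eta$, let $f_k^\theta$ be the sum of the $f_k^m$ with $|m-m_\theta|\le C\log(L/\eta)$. By \eqref{eq:levels}, replacing $f_i,f_{i'}$ by $f_i^\theta,f_{i'}^\theta$ at each scale $\theta$ makes a total error $O(\eta)$. Moreover, $\sum_\theta[f_k^\theta]^2\lesssim\log(L/\eta)$. Let $\|\Lambda_b(f_o)\|$ be the norm of $\Lambda_b$ as a bilinear form in the other two step solutions. By (D2),
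\begin{equation}\label{eq:sharp}
\sum_b|\Lambda_b|\lesssim\eta+\log(L/\eta)\,\sup_\theta\sum_A\ \sup_{b\text{ with parameters }\theta,A}\|\Lambda_b(f_o)\| .
\end{equation}
With $\eta=1/L$, Lemma \ref{box}(i) bounds this by $C\lambda^{-1/2}\log^CL$. Interpolating with \eqref{eq:lossy}, and doing the same with the two bounds of Case 1, proves Proposition \ref{trilinear}. \qed

\medskip
\noindent\underline{\textbf{Low frequencies.} Proof of Proposition \ref{low}.}
We may assume that $\mu$ is small and $N=N_\mu$. Then $\lambda_1\approx\lambda_2$ and $o=0$. Let $\mu^{1/4}\le\eta<\frac12$.

As $N$ is free, it cannot carry the high modulation in the far part. By \eqref{eq:E4} on cubes of side $c_0\mu$, the far part is $O(\mu^{1/4}\lambda^{-1/2})$. For the near part we use \eqref{eq:sharp}, whose proof preserves the time supports of $u_1$ and $u_2$. By Lemma \ref{box}(i), the terms with $\lambda>\eta^{-4}$ or $A>\eta^{-4}$ contribute $O(\eta\log^C(1/\mu))$. To the others we apply Lemma \ref{box}(iii), with a large power of $\eta$ in place of $\eta$. This gives
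\begin{equation}\label{eq:Sbound}
\cS_\mu(N;I)\lesssim\log^C(1/\mu)\Big(\eta+\eta^{-C}\sup\|P_{B_0}N\|_{S(I)}\Big),
\end{equation}
where the supremum is over triples with $\lambda,A\le\eta^{-4}$. By \eqref{eq:oneb}, the same holds with $P_{B_0}N^\theta$ in place of $P_{B_0}N$.

For (a), take $\eta=\mu^{2\gamma}$ and $1/q=\frac12-\gamma$. If $\cS_\mu(N;I)\geq\frac12\mu^\gamma$, then $\|P_{B_0}N^\theta\|_{S(I)}\geq\mu^{C\gamma}$ for some box. By H\"older's inequality in time and \eqref{eq:E3},
\[
\sum_I\|P_{B_0}N^\theta\|_{S(I)}^q\lesssim\mu^{-q\gamma}\|P_{B_0}N^\theta\|_2^q .
\]
For fixed dyadic parameters, the distinct boxes $B_0$ have bounded overlap. So the sum of $\|P_{B_0}N^\theta\|_2^2$ over all boxes is $O(\log^C(1/\mu))$. The number of intervals in question is therefore $O(\mu^{-C_1\gamma})$, with $C_1$ absolute.

For (b), the kernel estimate preceding \eqref{eq:E3} gives
\[
\|P_{B_0}N(t)\|_{L^\infty_yL^2_{x_1}}\lesssim\mu\,\ell^{1/2}\int_J\min\Big\{r^2,\frac\mu{|t-t'|}\Big\}\,dt'\lesssim\mu^2\ell^{1/2}\log W_\mu .
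\]
Hence $\|P_{B_0}N\|_{S(\R)}\lesssim\mu^{3/2}\ell^{1/2}r^{-1}\mu^{-1/10}\lesssim(A\lambda)^{1/2}\mu^{2/5}$. Insert this in \eqref{eq:Sbound}, and take $\eta$ to be a small absolute power of $\mu$. \qed

\begin{thebibliography}{99}
\bibitem{BBC} I. Bejenaru, V. Borges and T. Chan, \emph{Transference theory for the trilinear restriction estimate and an application to the quadratic NLS in 3D}, arXiv:2610.22237.
\bibitem{BH} I. Bejenaru and S. Herr, \emph{Convolutions of singular measures and applications to the Zakharov system}, J. Funct. Anal. 261 (2011).
\bibitem{BoCh} V. Borges and T. Chan, \emph{Scattering for the Klein-Gordon-Schr\"odinger system in three dimensions with radial data}, arXiv:2604.10366.
\bibitem{Bo} J. Bourgain, \emph{Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case}, J. Amer. Math. Soc. 12 (1999).
\bibitem{BC} J. Bourgain and J. Colliander, \emph{On wellposedness of the Zakharov system}, Int. Math. Res. Not. (1996).
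\bibitem{Ca} T. Candy, \emph{Minimal non-scattering solutions for the Zakharov system}, arXiv:2205.08867.
\bibitem{CN} T. Candy and K. Nakanishi, \emph{Scattering for the 4D Zakharov system below the ground state}, arXiv:2606.19634.
\bibitem{Co} E. Compaan, \emph{Smoothing for the Zakharov \& Klein-Gordon-Schr\"odinger systems on Euclidean spaces}, arXiv:1605.05410.
\bibitem{DHR} T. Duyckaerts, J. Holmer and S. Roudenko, \emph{Scattering for the non-radial 3D cubic nonlinear Schr\"odinger equation}, Math. Res. Lett. 15 (2008).
\bibitem{FV} P. Friz and N. Victoir, \emph{Multidimensional Stochastic Processes as Rough Paths}, Cambridge University Press, 2010.
\bibitem{GTV} J. Ginibre, Y. Tsutsumi and G. Velo, \emph{On the Cauchy problem for the Zakharov system}, J. Funct. Anal. 151 (1997).
\bibitem{Guo} Z. Guo, \emph{Sharp spherically averaged Strichartz estimates for the Schr\"odinger equation}, Nonlinearity 29 (2016).
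\bibitem{GLNW} Z. Guo, S. Lee, K. Nakanishi and C. Wang, \emph{Generalized Strichartz estimates and scattering for 3D Zakharov system}, Comm. Math. Phys. 331 (2014).
\bibitem{GN1} Z. Guo and K. Nakanishi, \emph{Small energy scattering for the Zakharov system with radial symmetry}, Int. Math. Res. Not. (2014).
\bibitem{GN2} Z. Guo and K. Nakanishi, \emph{Global dynamics above the ground state energy for the 3D Zakharov system}, arXiv:2608.14993.
\bibitem{GNW} Z. Guo, K. Nakanishi and S. Wang, \emph{Global dynamics below the ground state energy for the Zakharov system in the 3D radial case}, Adv. Math. 238 (2013).
\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).
\bibitem{HPS} Z. Hani, F. Pusateri and J. Shatah, \emph{Scattering for the Zakharov system in 3 dimensions}, Comm. Math. Phys. 322 (2013).
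\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
\bibitem{MN} N. Masmoudi and K. Nakanishi, \emph{Uniqueness of solutions for Zakharov systems}, Funkcial. Ekvac. 52 (2009).
\bibitem{Me} F. Merle, \emph{Blow-up results of virial type for Zakharov equations}, Comm. Math. Phys. 175 (1996).
\bibitem{MV} C. Mukherjee and S. R. S. Varadhan, \emph{Brownian occupation measures, compactness and large deviations}, Ann. Probab. 44 (2016).
\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
\bibitem{We} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983).
\bibitem{Ya} K. Yajima, \emph{Existence of solutions for Schr\"odinger evolution equations}, Comm. Math. Phys. 110 (1987).
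\bibitem{Za} V. E. Zakharov, \emph{Collapse of Langmuir waves}, Soviet Phys. JETP 35 (1972).
\end{thebibliography}

\end{document}
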